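# Factoring Homeomorphisms of Euclidean Space into Axial Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Problem 20 of the Scottish Book, Ulam asked whether every homeomorphism of $\mathbb R^d$ can be approximated by finite compositions of *axial* homeomorphisms, each of which changes only one coordinate. Eggleston showed that uniform approximation is impossible in the plane. In this paper we settle the problem in all higher dimensions. For $d=3$ and $d\ge5$ every homeomorphism of $\mathbb R^d$ is *exactly* a composition of axial homeomorphisms, and the number of factors is bounded in terms of $d$ alone. For $d=4$ approximation fails even on compact sets.

We also prove that for every $d\ge3$ each diffeomorphism of $\mathbb R^d$ is a composition of boundedly many axial diffeomorphisms. The main geometric step is to straighten an arbitrarily knotted and twisted arc in $\mathbb R^3$ with a constant number of such maps.

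## 1 Introduction

A map of $\mathbb R^d$ is *axial* if it changes at most one coordinate. In the 1930s Ulam [19, Problem 20] asked whether finite compositions of axial homeomorphisms approximate every homeomorphism of the plane, and he posed the same question in higher dimensions. Eggleston [10] proved in 1955 that uniform approximation fails in the plane. Winding is an obstruction there: a fixed number of axial maps can turn one point around another only a bounded number of times.

On compact sets more is known. A compactly supported diffeomorphism that is $C^1$-close to the identity is a product of $d$ axial maps, so one can factor an isotopy by cutting it into short pieces. Teshima et al. [22] use this to prove that invertible neural networks are universal approximators. Together with the classical smoothing theorems, it gives approximation on compact sets for $d\neq4$. However, the number of factors grows with the map, the compact set, and the accuracy. To our knowledge, uniform approximation on $\mathbb R^d$ has remained open for $d\ge3$.

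In this paper we consider exact factorizations of bounded length. For real functions, Kolmogorov's superposition theorem [16] gives an exact representation of bounded size, but its building blocks are not invertible. We obtain such a representation inside the group of homeomorphisms. It follows that, for $d\geq2$, Ulam's question has a positive answer precisely when $d\notin\{2,4\}$.

**Paper Outline.** Section 2 collects our tools. In Section 3 we show that, near an arc, every orientation-preserving diffeomorphism agrees with a bounded product of axial maps. In $\mathbb R^3$ this requires us to remove all twists and all crossings simultaneously. In Section 4 we use this result to factor diffeomorphisms (Theorem 3).

A bound for diffeomorphisms does not pass to uniform limits, since the factors need not converge. In Section 5 we show that suitable factorizations can absorb a small change of their product without becoming longer. A category argument then gives the exact factorization of homeomorphisms (Theorem 4). We end with dimension four (Theorem 5). Every proof that is sketched or omitted in the main text is given in full in the appendix.

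## 2 Preliminaries

Throughout, $d\ge3$, smooth means $C^\infty$, and the constants in $O(1)$ depend only on $d$. Products of maps are compositions, read from right to left. We write points as $(u,z)\in\mathbb R^{d-1}\times\mathbb R$, put $\pi(u,z)=u$, and call the $z$-direction *vertical*. For an open set $U$, let $\mathcal D(U)$ be the group of diffeomorphisms joined to the identity by a smooth isotopy with compact support in $U$. Compactly supported maps are extended by the identity.

**Moves.** An axial map is *$i$-axial* if it changes only $x_i$, and *increasing* if it is increasing on the lines in that direction. A *move* is a compactly supported axial diffeomorphism. A *$C^0$-move* is a compactly supported axial homeomorphism. The *cost* of a diffeomorphism is the least number of moves of which it is the product.

An increasing axial diffeomorphism $a$ agrees with a move on any given compact set: cut off the velocity field of the isotopy $(1-t)\,\mathrm{id}+ta$. We use this without mention when only a compact set matters. The same argument applies, near $K$, to an increasing axial embedding that is defined only near a compact set $K$ and fixes $K$ pointwise.

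A *box* is a product of $d$ open intervals, possibly unbounded. Maps in disjoint boxes can be performed in parallel.

**Lemma 1.** *Let $B_1,B_2,\dots$ be a locally finite family of disjoint boxes, and let $f_n$ be a product of $k$ moves with $\operatorname{supp}f_n\subset B_n$. Then $\prod_n f_n$ is a product of $dk$ axial diffeomorphisms, which are moves if the family is finite. The same holds for $C^0$-moves and axial homeomorphisms.*

*Proof.* Choose a diffeomorphism $\mathbb R^d\to B_n$ that acts on each coordinate separately and is the identity on $\operatorname{supp}f_n$. Conjugation by it preserves $f_n$ and turns its factors into moves supported in $B_n$. Insert identities so that the axes run through $1,\dots,d$ exactly $k$ times. Then combine the factors that occupy the same position. ∎

**Sweeps.** Let $\Omega_n$ be the set of real $n\times n$ matrices whose leading principal minors are positive, and put $\Omega=\Omega_d$. This set is open, and it is path-connected by the LDU decomposition. It contains the positive definite matrices and all matrices at operator distance less than $1$ from $I$. It is preserved by left multiplication with lower triangular matrices and by right multiplication with upper triangular matrices, provided their diagonals are positive.

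A *sweep* is a smooth map $f:\mathbb R^d\to\mathbb R^d$ at bounded distance from the identity with $Df\in\Omega$ everywhere. Every move is a sweep.

**Lemma 2.** *Every sweep $f$ is a product $a_d\cdots a_1$, where $a_i$ is an increasing $i$-axial diffeomorphism supported in $\operatorname{supp}f$. A smooth map that fixes a compact set $K$ pointwise and has derivative in $\Omega$ on $K$ agrees near $K$ with a product of $d$ moves.*

*Proof.* The Jacobian of $F_i=(f_1,\dots,f_i,x_{i+1},\dots,x_d)$ is the $i$-th leading minor of $Df$. Hence $F_i$ is a proper local diffeomorphism of $\mathbb R^d$, and thus a diffeomorphism. Take $a_i=F_iF_{i-1}^{-1}$. In the second situation each $F_i$ fixes $K$ pointwise and is therefore an embedding near $K$. The same formula applies, and we cut off the $a_i$. ∎

The next lemma is a one-parameter variant of a theorem of Vaserstein [24].

**Lemma 3.** *For $n\ge3$ there is a number $q(n)$ such that every path in $GL^+(n)$ starting at $I$ is a pointwise product of $q(n)$ paths in $\Omega_n$ starting at $I$. Every smooth path in $GL^+(n)$ is a product of $2q(n)$ smooth paths in $\Omega_n$.*

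The formula in Lemma 2 also factors linear maps in $\Omega$. Hence every orientation-preserving affine map is a product of $O(1)$ increasing axial maps.

**Grids.** We use shifted grids as in [16]. Given $M\ge d+1$ and a mesh $\rho>0$, *grid $m$* (for $1\le m\le M$) consists of the cubes
$$\rho\bigl(v+\tfrac mM(1,\dots,1)+[0,1]^d\bigr),\qquad v\in\mathbb Z^d.$$
Removing a margin of width $\rho/(4M)$ from a cube leaves its open *patch*. Removing a margin of width $\rho/(3M)$ leaves its closed *core*. The patches of one grid have disjoint closures. Every point lies in a core of all but at most $d$ grids, since each coordinate excludes at most one grid.

**Known results.** We use the following four theorems.

**(A)** Let $U$ be $\mathbb R^d$ or $S^{d-1}\times\mathbb R$, and let $\mathrm{id}\ne s\in\mathcal D(U)$. There is an $n$ such that every element of $\mathcal D(U)$ is a product of at most $n$ conjugates of $s^{\pm1}$. This combines the simplicity of $\mathcal D(U)$, due to Thurston [23], with the boundedness of its conjugation-invariant norms, due to Burago, Ivanov, and Polterovich [5, Theorem 1.17].

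**(B)** Let $d\ne4$. For every homeomorphism $f$ of $\mathbb R^d$ and every continuous function $\varepsilon>0$ there is a diffeomorphism $g$ with $|g(x)-f(x)|<\varepsilon(x)$ for all $x$. See Moise [20] and Munkres [21] for $d=3$. For $d\ge5$ see Connell [6] and Bing [3], together with Kirby's stable homeomorphism theorem [14].

**(C)** Let $O_1,\dots,O_r$ be an open cover of the torus $\mathbb R^d/\mathbb Z^d$. Every homeomorphism sufficiently close to the identity is a product $\varphi_r\cdots\varphi_1$ with $\operatorname{supp}\varphi_m\subset O_m$ (Edwards and Kirby [9]; see [18, Proposition 2.3]). The same holds in $\mathbb R^d$ when $O_m$ is the union of the patches of grid $m$ and closeness is measured by a positive continuous function. For this version one applies the relative deformation theorem [9, Theorem 5.1] in each patch, one grid after another, making the map the identity near all cores treated so far.

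**(D)** If $A$ is a non-meager analytic subset of a Polish group, then $A^{-1}A$ is a neighborhood of the identity (Pettis; see [13, Theorems 9.9 and 21.6]).

## 3 Straightening arcs

An *arc* is a smooth embedding of a compact interval. An arc $\gamma$ is *flat* if $\pi\gamma$ is also an arc. In this section $J$ is a compact segment of the $z$-axis.

### 3.1 Twists

**Lemma 4.** *An orientation-preserving embedding $g$ of a neighborhood of $J$ that fixes $J$ pointwise agrees near $J$ with a map of cost $O(1)$.*

*Proof. (Sketch)* By Lemma 2 it suffices to realize the action of $Dg$ on the normal directions, up to a small error. For $d\ge4$ we use Lemma 3. For $d=3$ this action may rotate arbitrarily often. Three moves take $J$ to a planar spiral with any prescribed angle function $\theta$. Reflecting in the plane of the spiral, moving back, and composing with a fixed reflection produces approximately the rotation by $2\theta$. ∎

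The two shears in the next proof are a classical device of Klee [15].

**Lemma 5.** *Let $h$ be an orientation-preserving embedding of a neighborhood of $J$ such that $\gamma(t)=h(0,t)$ is flat. Then $h$ agrees near $J$ with a map of cost $O(1)$.*

*Proof.* Since $\pi\gamma$ is an embedding, there is a smooth function $\psi$ on $\mathbb R^{d-1}$ with $\psi(\pi\gamma(t))=\gamma_d(t)-t$. Extend $\pi\gamma$ smoothly to $\mathbb R$. Let $\Phi$ be the map $(u,z)\mapsto(u+\pi\gamma(z),z)$ followed by $(u,z)\mapsto(u,z+\psi(u))$. Then $\Phi$ is a product of $d$ increasing axial maps and agrees with $h$ on $J$. Apply Lemma 4 to $\Phi^{-1}h$. ∎

### 3.2 Crossings

A crossing in the diagram of an arc can be removed by pulling a finger along the arc and past its end. Such finger moves are used to construct meander diagrams of knots [2, 11]. They are naturally sequential, because later fingers must follow the detours made by earlier ones. We place the fingers at different heights so that all of them can be pulled at once.

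**Lemma 6.** *For every arc $\gamma$ there is a map $\Phi$ of cost $O(1)$ such that $\Phi\gamma$ is flat.*

*Proof. (Sketch)* For $d\ge4$ general position suffices. For $d=3$ we number the crossings backwards by their second visit. At crossing $j$ we pull a finger out of the earlier strand. It goes up to height $j$ if that strand is the upper one, and down to height $-j$ otherwise. It then follows the current diagram past the end of the arc. By Lemma 5 each finger has cost $O(1)$. A single vertical move puts the supports of the fingers into disjoint slabs, and Lemma 1 combines them. ∎

**Theorem 1.** *Let $h$ be an orientation-preserving smooth embedding of a neighborhood of an arc $\alpha$ in $\mathbb R^d$. Then $h$ agrees near $\alpha$ with a map of cost $O(1)$.*

*Proof.* Parametrize $\alpha$ by $J$. Lemma 6 and the shears in Lemma 5 give maps $\Phi_1,\Phi_2$ of cost $O(1)$ with $\Phi_1|_J=\alpha$ and $\Phi_2|_J=h\alpha$. Apply Lemma 4 to $\Phi_2^{-1}h\Phi_1$. ∎

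## 4 Factoring diffeomorphisms

### 4.1 Compact support

Cost is not invariant under conjugation, so (A) does not bound it directly. We therefore bound the cost of all conjugates of one kind of move.

Fix a nonzero smooth vector field on $\mathbb R$ with support in $(0,1)$, and let $\xi^t$ be its flow. For a compactly supported smooth function $\eta$ on $\mathbb R^{d-1}$ put
$$s_\eta(u,z)=(u,\xi^{\eta(u)}(z)).$$
This is a move, and $s_{\eta+\eta'}=s_\eta s_{\eta'}$. A *push* in an open set $U$ is a map $hs_\eta h^{-1}$, where $h:\mathbb R^d\to U$ is an orientation-preserving smooth embedding. Pushes lie in $\mathcal D(U)$, and their inverses and conjugates in $\mathcal D(U)$ are pushes.

**Lemma 7.** *For every such $h$ and every compact set $K$ there is a $\delta>0$ with the following property. If $a$ is a move supported in $K$ with $\sup|a-\mathrm{id}|<\delta$, then $hah^{-1}$ has cost $O(1)$.*

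**Lemma 8.** *Every push has cost $O(1)$.*

*Proof.* Consider $hs_\eta h^{-1}$. Choose a compact neighborhood $K_0$ of $\operatorname{supp}\eta$, and take $\delta$ from Lemma 7 for $K=K_0\times[-1,2]$. Using $d$ fine grids in $\mathbb R^{d-1}$ and a partition of unity, we split $\eta$ into $d$ summands. We may therefore assume that $\eta$ is supported in finitely many disjoint open cubes in $K_0$, each of diameter less than $\delta$. Let $u_1,\dots,u_r$ be their centers.

Choose an arc that contains all segments $\{u_l\}\times[0,1]$. By Theorem 1, $h$ agrees with a map $\Phi$ of cost $O(1)$ on a neighborhood $V$ of these segments.

For $1\le i<d$ let $Y_i$ be a vector field on $\mathbb R^{d-1}$, parallel to the $i$-th axis and compactly supported in the cubes. On smaller concentric cubes that contain $\operatorname{supp}\eta$, let $Y_i(u)$ be the $i$-th component of $u_l-u$. Let $\chi$ be supported in $(-1,2)$ and equal to $1$ on $[0,1]$. The time-$T$ map $c_i$ of $\chi(z)Y_i(u)$ is a move to which Lemma 7 applies, whatever the value of $T$.

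Put $c=c_1\cdots c_{d-1}$. For $z\in[0,1]$ we have $c(u,z)=(c_0(u),z)$, where $c_0$ contracts the smaller cubes by the factor $e^{-T}$. Hence $s'=cs_\eta c^{-1}=s_{\eta\circ c_0^{-1}}$ is a move, and for large $T$ it is supported in $V$. Then
$$hs_\eta h^{-1}=(hch^{-1})^{-1}\,(\Phi s'\Phi^{-1})\,(hch^{-1}),$$
and all three factors have cost $O(1)$. ∎

**Theorem 2.** *For every $d\ge3$ there is an $N=N(d)$ such that each element of $\mathcal D(\mathbb R^d)$ has cost at most $N$.*

*Proof.* Apply (A) to one fixed nontrivial push, and use Lemma 8. ∎

By the proof of Lemma 1, an element of $\mathcal D(B)$, for a box $B$, is a product of $N$ moves supported in $B$.

### 4.2 Arbitrary support

**Theorem 3.** *For $d\ge3$, every diffeomorphism of $\mathbb R^d$ is a composition of $O(1)$ axial diffeomorphisms.*

*Proof. (Sketch)* We split the map into pieces supported in concentric shells, and the pieces into pushes. Each push splits into three factors, each of which avoids one of three fixed vertical lines. After $d$ axial maps, the factors that avoid a given line can be sorted into two families of disjoint slabs. Theorem 2 and Lemma 1 then apply. ∎

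## 5 Factoring homeomorphisms

We first work with *periodic* maps, that is, maps that commute with the translations in $\mathbb Z^d$. The periodic homeomorphisms form a Polish group $G$ in the uniform topology.

Let $A_i\subset G$ be the closed subgroup of $i$-axial maps, and put $\Sigma=A_d\cdots A_1$. The formula in Lemma 2 recovers the factors continuously from their product. Hence $\Sigma$ is homeomorphic to $A_d\times\dots\times A_1$ and is Polish. Convolution with a small nonnegative bump function turns an axial homeomorphism into a nearby axial diffeomorphism. It follows that the periodic sweeps are dense in $\Sigma$.

### 5.1 Loose sequences

Our factorizations must keep room for further corrections. We express this as a condition on derivatives. Let $q=q(d)$ be as in Lemma 3, and put $k=N+2q$.

A tuple $(t_1,\dots,t_k)\in\Omega^k$ is *loose* if a path in $\Omega^k$ with constant product $t_k\cdots t_1$ joins it to a tuple with $t_{N+1}=\dots=t_{N+q}=I$.

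**Lemma 9.** *The loose tuples form an open set. Every loose tuple is joined, by a smooth path with constant product, to a tuple whose first $N+q$ entries are $I$.*

A sequence $(S_1,\dots,S_k)$ of periodic sweeps is *loose* if, for every $x$, the tuple with entries $DS_i(S_{i-1}\cdots S_1x)$ is loose. Such a sequence can perform an arbitrary additional diffeomorphism in a tiny box and remain loose.

**Lemma 10.** *Let $(S_1,\dots,S_k)$ be loose with product $W$, and suppose that all partial products $S_i\cdots S_1$ are affine near a point $p$. Every sufficiently small neighborhood $U$ of $p$ contains a box $B\ni p$ with the following property. For each $b\in\mathcal D(B)$, extended periodically, there is a loose sequence with product $Wb$ whose partial products agree with the original ones outside $U+\mathbb Z^d$.*

### 5.2 Absorbing a perturbation

We need two auxiliary facts. The first allows us to modify a sweep locally.

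**Lemma 11.** *Let $C$ be a periodic sweep. Let $O_1,\dots,O_r$ be bounded open sets all of whose integer translates are disjoint, and let $K_l\subset O_l$ be compact. For every $\varepsilon>0$ there is a $\delta>0$ with the following property. For any sweeps $C_1,\dots,C_r$ within uniform distance $\delta$ of $C$, some $\tilde C\in\Sigma$ within distance $\varepsilon$ of $C$ agrees with $C_l$ on $K_l$ for all $l$.*

The second uses Anderson's commutator construction [1].

**Lemma 12.** *Every compactly supported homeomorphism $\beta$ of $\mathbb R^d$ equals $FbF^{-1}b^{-1}$ for some compactly supported homeomorphism $F$ and some $b\in\mathcal D(\mathbb R^d)$. If $d\ne4$, then $\beta$ is a uniform limit of elements of $\mathcal D(\mathbb R^d)$ supported in a common compact set.*

*Proof.* Choose $p\notin\operatorname{supp}\beta$. Let $b$ agree, on a ball around $p$ that contains $\operatorname{supp}\beta$, with a homothety of very small ratio centered at $p$. The sets $b^n(\operatorname{supp}\beta)$, $n\ge0$, are disjoint and converge to $p$. So $F=\prod_{n\ge0}b^n\beta b^{-n}$ is a homeomorphism, and $F\,(bFb^{-1})^{-1}=\beta$. For the second claim, use (B) to replace $F$ by nearby diffeomorphisms. A conjugate of $b$ by any diffeomorphism lies in $\mathcal D(\mathbb R^d)$. ∎

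Put $M=(d+1)^2$. A *block* is a sequence $(C,S_1,\dots,S_k,C')$ of elements of $\Sigma$, and a *word* is a sequence of $M$ blocks. Let $\mu(w)\in G$ be the composition of the entries of a word $w$, with earlier entries applied first.

Let $X_0$ be the set of words whose entries are periodic sweeps and in which the middle part $(S_1,\dots,S_k)$ of every block is loose. It contains the word consisting of identities. Let $X$ be the closure of $X_0$ in $\Sigma^{M(k+2)}$. Then $X$ is Polish and $\mu$ is continuous. By density, $X$ contains every word with loose middle parts, whatever its outer entries are.

**Lemma 13.** *Let $d\ne4$. For every nonempty open set $\mathcal U\subset X$, the closure of $\mu(\mathcal U)$ has nonempty interior in $G$.*

*Proof. (Sketch)* We make the middle part of block $m$ affine on the patches of grid $m$, and cut these patches into small parallelepipeds. The first entry of the block squeezes most of each parallelepiped into a box given by Lemma 10, and the last entry undoes the squeeze. The Bruhat decomposition provides edge directions for which both entries stay in $\Sigma$. The block can then perform arbitrary diffeomorphisms in most of each parallelepiped. By general position, the regions served by the $M$ blocks cover the torus, and (C) distributes any small perturbation among them. ∎

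### 5.3 Exact factorization

We conclude with a category argument, in the spirit of Kahane's proof [12] of the superposition theorem.

**Theorem 4.** *Let $d=3$ or $d\ge5$. Every homeomorphism of $\mathbb R^d$ is a composition of $O(1)$ axial homeomorphisms. If it has compact support, then the factors can be chosen with compact support.*

*Proof.* By Lemma 13, the preimage under $\mu$ of a closed nowhere dense set is nowhere dense in $X$. By Baire's theorem the analytic set $\mu(X)$ is therefore not meager. By (D), every periodic homeomorphism near the identity is a product of $O(1)$ periodic axial homeomorphisms.

Next let $\beta$ have compact support, and write $\beta=FbF^{-1}b^{-1}$ as in Lemma 12. Conjugation by a homothety preserves axial maps, so we may assume that $F$ and $b$ are supported in a tiny cube. The periodic extension of $F$ is then near the identity and is a product of $O(1)$ periodic axial maps.

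We cut off these factors. If $a$ is an $i$-axial factor, replace its $i$-th component by the median of that component, $x_i-\psi$, and $x_i+\psi$. Here $\psi\ge0$ is compactly supported, $\frac12$-Lipschitz, and large on a large ball. The result is a $C^0$-move that equals $a$ on the ball. We obtain a product $F'$ of $O(1)$ $C^0$-moves that agrees with $F$ on $\operatorname{supp}b$. Thus $\beta=F'bF'^{-1}b^{-1}$, and Theorem 2 finishes the compactly supported case.

Finally let $f$ be arbitrary, and fix $d+1$ grids. By (B) and (C) there is a diffeomorphism $g$ with $gf^{-1}=\varphi_{d+1}\cdots\varphi_1$, where $\varphi_m$ is supported in the patches of grid $m$. By the compactly supported case and Lemma 1, each $\varphi_m$ is a product of $O(1)$ axial homeomorphisms. Theorem 3 factors $g$. ∎

Dimension four is a true exception, because smooth approximation fails there, as Donaldson and Sullivan showed [8]. We include a short derivation of what we need.

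**Theorem 5.** *Some homeomorphism of $\mathbb R^4$ is not a locally uniform limit of finite compositions of axial homeomorphisms.*

*Proof.* By convolution, axial homeomorphisms are locally uniform limits of diffeomorphisms, and hence so are their compositions. If the statement were false, every homeomorphism of $\mathbb R^4$ would be such a limit.

There is an open set $U\subset\mathbb R^4$ that is not diffeomorphic to $\mathbb R^4$ but admits a homeomorphism $\varphi:\mathbb R^4\to U$ [7]. Let $B$ be a closed ball centered at the origin. By the generalized Schoenflies theorem [4], $\varphi|_B$ extends to a homeomorphism of $\mathbb R^4$. A diffeomorphism that is close enough to $\varphi$ on $B$ maps $B$ to a smooth ball in $U$ whose interior contains $\varphi(\frac12B)$. So $U$ is the union of a sequence of smooth closed balls, each in the interior of the next. By the disc theorem, $U$ is diffeomorphic to $\mathbb R^4$, a contradiction. ∎

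## A Omitted proofs

### Proof of Theorem 3

A coordinate reflection is axial, so we may assume that $f$ preserves orientation. Then there is a smooth isotopy $f_t$ from the identity to $f$.

*Shells.* We start with a standard decomposition (compare [17]). The map $(t,x)\mapsto f_t(x)$ is proper. We can therefore choose spheres around the origin, with radii tending to infinity, whose tracks under $f_t$ lie in a locally finite family of disjoint open round shells. Cutting off the velocity field gives an isotopy $g_t$ that is compactly supported in each of these shells and agrees with $f_t$ near the spheres. The isotopy $g_t^{-1}f_t$ is the identity near the spheres.

It thus suffices to factor maps $\prod_n g_n$ with $g_n\in\mathcal D(U_n)$, where the $U_n$ form a locally finite family of disjoint round shells and at most one ball. All shells are diffeomorphic. By (A) we may therefore assume that each $g_n$ is a push $h_ns_{\eta_n}h_n^{-1}$ in $U_n$.

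*Avoiding a line.* The triples
$$\bigl(\pi h_n(u,z_1),\ \pi h_n(u,z_2),\ \pi h_n(u,z_3)\bigr)$$
form a null set in $(\mathbb R^{d-1})^3$, because $d+2<3(d-1)$. Choose $(w_1,w_2,w_3)$ outside all these sets. For each $n$, the three closed sets
$$Q_{n,i}=\{u: w_i\in\pi h_n(\{u\}\times[0,1])\}$$
have empty intersection. A partition of unity splits $\eta_n$ into three functions, of which the $i$-th has support disjoint from $Q_{n,i}$. The support of the corresponding push avoids the vertical line over $w_i$. We treat the three lines separately. After conjugating by a translation, we may assume that the closed set $K=\bigcup_n\operatorname{supp}g_n$ avoids the $z$-axis.

*Slabs.* On each bounded range of $z$, the function $|u|$ has a positive lower bound on $K$. So there is a smooth $\lambda>0$ with $\lambda(z)|u|\ge|z|$ on $K$. The map
$$\Phi(u,z)=\bigl(\lambda(z)u,\ z+|\lambda(z)u|^2\bigr)$$
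is a product of $d$ axial diffeomorphisms. On $\Phi(K)$ we have $z\ge|u|^2-|u|$. Hence each half-space $\{z\le c\}$ meets $\Phi(K)$ in a compact set, and so it meets only finitely many of the sets $K_n=\Phi(\operatorname{supp}g_n)$.

Choose levels $z_0<z_1<\cdots$ tending to infinity, with $z_0$ below $\Phi(K)$, such that every $K_n$ that meets $\{z\le z_j\}$ lies in $\{z<z_{j+1}\}$. Assign $n$ to the least $j$ for which $K_n$ meets $\{z\le z_j\}$. The product of the finitely many maps $\Phi g_n\Phi^{-1}$ assigned to $j$ lies in $\mathcal D(\mathbb R^d)$ and is supported in the slab $\{z_{j-1}<z<z_{j+1}\}$. By Theorem 2 it has cost at most $N$. Apply Lemma 1 once to the even and once to the odd values of $j$. ∎

### Proof of Lemma 3

By polar decomposition it suffices to treat a path $\gamma$ in $SO(n)$. Call a path *small* if it starts at $I$ and stays at operator distance less than $1$ from $I$. Small paths lie in $\Omega_n$. A planar rotation by less than $\pi/4$ has distance less than $1$ from $I$.

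For $n=3$, lift $\gamma$ to a path of unit quaternions starting at $1$. After multiplication by a small path, the lift avoids $-1$ by general position. It is then $\exp v(t)$ for a continuous path $v$ of imaginary quaternions with $v(0)=0$ and $|v|<\pi$. So $\gamma$ is the eighth power of a small path.

For $n\ge4$, after multiplication by a small path, $\gamma(t)e_n$ avoids $-e_n$. Let $R(t)$ be the planar rotation by an angle less than $\pi$ that takes $e_n$ to $\gamma(t)e_n$. Then $R$ is the fourth power of a small path, and $R^{-1}\gamma$ lies in $SO(n-1)$. The first claim follows by induction.

An arbitrary path is a path starting at $I$ times a constant matrix. By the first claim, that matrix is a product of $q(n)$ matrices in $\Omega_n$. If the path is smooth, approximate all factors but one by smooth paths and solve for the remaining factor. This is possible because $\Omega_n$ is open. ∎

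### Proof of Lemma 4

Along $J$ the derivative of $g$ has the form $\begin{pmatrix}A(t)&0\\ *&1\end{pmatrix}$ with $\det A(t)>0$. Call $A$ the *normal derivative* of $g$. Normal derivatives multiply under composition. If $A(t)\in\Omega_{d-1}$ for all $t$, then Lemma 2 applies to $g$.

Let $d\ge4$. By Lemma 3, $A$ is a product of $O(1)$ smooth paths $B_l$ in $\Omega_{d-1}$. Lemma 2 applies to each map $(u,z)\mapsto(B_l(z)u,z)$. After dividing $g$ by their product, the normal derivative is $I$, and Lemma 2 applies once more.

Let $d=3$, and identify the $u$-plane with $\mathbb C$. Write $A(t)=e^{2i\theta(t)}S(t)$, with $S(t)$ symmetric positive definite and $\theta$ smooth, and extend $\theta$ to $\mathbb R$. For $\lambda>0$ put $\beta(t)=e^{\lambda t+i\theta(t)}$. Let $\ell$ be a smooth function on $\mathbb C$ that equals $\lambda^{-1}\log|u|$ near the points $\beta(t)$ with $(0,t)\in J$. Define
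$$\Phi(u,z)=\bigl(u+\beta(z),\ z-\ell(u+\beta(z))\bigr).$$
This is a product of three increasing axial maps, and $\Phi(0,t)=(\beta(t),0)$ on $J$.

Let $r(u,z)=(u,-z)$ and $r'(u,z)=(-\bar u,z)$. The map $\Psi=\Phi^{-1}r\Phi r'$ fixes $J$ pointwise. It equals $\Phi^{-1}(r\Phi r)(rr')$, where $r\Phi r$ is a product of three increasing axial maps and $rr'$ is a rotation. So $\Psi$ agrees near $J$ with a map of cost $O(1)$.

Along $J$ we have $D\Phi(v,0)=(v,-\lambda^{-1}\operatorname{Re}(v/\beta))$. Applying $r$ and then $D\Phi^{-1}$ shows that the normal derivative of $\Phi^{-1}r\Phi$ is
$$v\mapsto v-\frac2\lambda\operatorname{Re}(v/\beta)\,\beta'
= v-2\operatorname{Re}(v/\beta)\Bigl(1+\frac{i\theta'}{\lambda}\Bigr)\beta .$$
As $\lambda\to\infty$ this converges, uniformly on $J$, to $v\mapsto-e^{2i\theta}\bar v$. Hence the normal derivative of $\Psi$ converges to the rotation $e^{2i\theta}$, and that of $\Psi^{-1}g$ converges to $S$. For large $\lambda$ the latter lies in $\Omega_2$ along all of $J$, and Lemma 2 applies. ∎

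### Proof of Lemma 6

A sufficiently small smooth perturbation of an arc is realized by a compactly supported sweep, at cost at most $d$. For $d\ge4$, a generic perturbation is flat.

Let $d=3$. After a perturbation and a vertical scaling we have an arc $\gamma_0:[0,1]\to\{|z|<\frac12\}$ whose *diagram* $\pi\gamma_0$ is a generic immersion. Its only multiple points are transversal double points
$$c_j=\pi\gamma_0(s_j)=\pi\gamma_0(t_j),\qquad 0<s_j<t_j<1,$$
which we number so that $t_1>\dots>t_n$.

We construct diffeomorphisms $P_j$, signs $\sigma_j$, and open discs $\Delta_j$ around $c_j$. Put $\gamma_j=P_j\gamma_{j-1}$, and define a slab and a cylinder by
$$Z_j=\{|z-\sigma_jj|<\tfrac12\},\qquad Q_j=\Delta_j\times(-j-\tfrac12,\,j+\tfrac12).$$
We maintain four properties.

1. The diagram $\pi\gamma_j$ is an immersion whose only multiple points are $c_{j+1},\dots,c_n$, and over a neighborhood of these points $\gamma_j$ agrees with $\gamma_0$.
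2. The map $P_j$ has cost $O(1)$.
3. The support of $P_j$ lies in $Z_j\cup Q_j$.
4. The disc $\Delta_j$ is disjoint from $\Delta_i$ and from $\pi(\operatorname{supp}P_i)$ for $i<j$. Neither $\overline{\Delta_j}$ nor $\pi(\operatorname{supp}P_j)$ contains a point $c_l$ with $l>j$.

By property 3, $\gamma_j$ lies in $\{|z|<j+\frac12\}$.

*One finger.* Suppose that $\gamma_{j-1}$ is constructed. By property 4 for the earlier steps, we can choose $\Delta_j$ as required. All remaining crossings have both parameters at most $t_j$. So $\pi\gamma_{j-1}([t_j,1])$ is an embedded arc that meets the rest of the diagram only at $c_j$.

Extend this planar arc slightly at both ends and take a thin tubular neighborhood. This gives a smooth embedding $E(\tau,\nu)$ of a neighborhood of the rectangle $[-1,2]\times[-1,1]$ into the plane, with $E(0,0)=c_j$. We choose it so that the diagram meets the image of the rectangle in exactly two pieces. The *tail* $E([-1,1]\times\{0\})$ is a terminal piece of the diagram and ends at $E(1,0)$. The *branch* $E(\{0\}\times[-1,1])$ is a piece around the parameter $s_j$. We use the same names for the corresponding parts of $\gamma_{j-1}$.

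Suppose that the branch passes above the tail at $c_j$, and put $\sigma_j=1$. The other case is symmetric, with $\sigma_j=-1$. Let $b(\nu)$ be the height of the branch over $E(0,\nu)$. Choose a bump function $0\le\chi\le1$ with $\chi(0)=1$, and set
$$H(\tau,\nu)=b(\nu)+(1-\chi(\tau))\,(j-b(0)).$$
Consider the flat arc $\kappa(\tau)=(E(\tau,0),H(\tau,0))$ for $\tau\in[-1,2]$. The tail is lower than $j$ everywhere and lower than $b(0)$ near $c_j$. So if the support of $\chi$ is small enough, then $\kappa$ passes strictly above the tail and lies in $Z_j\cup Q_j$.

Define
$$h(\nu,\zeta,\tau)=\bigl(E(\tau,\nu),\ H(\tau,\nu)\pm\zeta\bigr),$$
with the sign chosen so that $h$ preserves orientation. By Lemma 5, $h$ agrees with a map $\Phi_j$ of cost $O(1)$ on a neighborhood of $\{(0,0)\}\times[-1,2]$. Let $a$ be a move that changes only $\tau$, takes $(0,0,0)$ to $(0,0,\frac32)$, and is supported in a very thin neighborhood of $\{(0,0)\}\times[-\frac12,\frac74]$. Put
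$$P_j=hah^{-1}=\Phi_ja\Phi_j^{-1}.$$
If the neighborhood is thin enough, then properties 2–4 hold and $P_j$ fixes the tail.

Thus $P_j$ moves only the branch, which is given by $\zeta=\tau=0$. The new branch projects to a curve $\nu\mapsto E(g(\nu),\nu)$, where $g(0)=\frac32$ and $g$ vanishes near $\pm1$. This curve is embedded and misses the tail. This proves property 1. In particular, $\gamma_n$ is flat.

*All fingers at once.* The compact set $\operatorname{supp}P_j\setminus Z_j$ lies in $Q_j$. Flow for a long time along a suitable vertical vector field, compactly supported in $Q_j$ and directed toward the level $z=\sigma_jj$. This gives a vertical move $Y_j$ with $Y_j(\operatorname{supp}P_j)\subset Z_j$.

For $i\ne j$ the set $\operatorname{supp}P_i$ misses $Q_j$. If $i<j$, this is property 4. If $i>j$, then both $Z_i$ and $Q_i$ miss $Q_j$. The cylinders are disjoint, so $Y=\prod_jY_j$ is a single move, and $YP_jY^{-1}$ is supported in $Z_j$. These maps have cost $O(1)$, and the slabs $Z_j$ are disjoint boxes. By Lemma 1, $YP_n\cdots P_1Y^{-1}$ has cost $O(1)$, and hence so does $P_n\cdots P_1$. ∎

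### Proof of Lemma 7

By Theorem 1, every point of $K$ has a neighborhood on which $h$ agrees with a map of cost $O(1)$. Take $d+1$ grids so fine that each patch $P$ meeting $h(K)$ lies in the image of such a neighborhood. Call the corresponding map $\Phi_P$. Let $O_l$ be the union of the sets $h^{-1}(P)$ over these patches of grid $l$.

Choose smooth functions $\chi_l\ge0$, compactly supported in $O_l$, whose sum is at most $1$ everywhere and equals $1$ on $K$. Choose $\delta$ so that the closed $\delta$-neighborhood of $\operatorname{supp}\chi_l$ lies in $O_l$ for each $l$.

Let $V_t$ be the velocity field of $(1-t)\,\mathrm{id}+ta$. It is parallel to the axis of $a$, is supported in $K$, and has norm less than $\delta$. Let $\psi_l$ be the time-one map of $(\chi_1+\dots+\chi_l)V_t$, so that $\psi_0=\mathrm{id}$ and $\psi_{d+1}=a$. A trajectory that starts farther than $\delta$ from $\operatorname{supp}\chi_l$ never meets this set. Hence $\psi_{l-1}^{-1}\psi_l$ is a move supported in $O_l$.

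This move is a product of moves $a_P$ supported in the disjoint sets $h^{-1}(P)$. Each map $ha_Ph^{-1}=\Phi_Pa_P\Phi_P^{-1}$ has cost $O(1)$ and is supported in $P$. By Lemma 1, $h\psi_{l-1}^{-1}\psi_lh^{-1}$ has cost $O(1)$. The product of these $d+1$ maps is $hah^{-1}$. ∎

### Proof of Lemma 9

Describe a tuple by its partial products $L_i=t_i\cdots t_1$. For fixed $L_k$, the admissible $(L_1,\dots,L_{k-1})$ form an open subset of a Euclidean space. Paths with constant product can therefore be smoothed.

Consider a loose tuple $(L_i)$, a path that witnesses this, and a nearby tuple $(L_i')$. Keep $L_k'$ fixed, move $L_1',\dots,L_{k-1}'$ linearly to $L_1,\dots,L_{k-1}$, and then follow the given path in these $k-1$ coordinates. By compactness, all entries stay in $\Omega$ if $(L'_i)$ is close enough. The path ends with $L_N=\dots=L_{N+q}$, so the nearby tuple is loose.

For the second claim, split a tuple into groups of $N$, $q$, and $q$ entries. We may assume that the middle group consists of identities. Move all entries of the first and last groups to $I$ inside $\Omega$. To keep the total product constant, the product of the middle group must follow a prescribed path starting at $I$. Lemma 3 provides entries that do so. Then move the middle entries to $I$ and compensate in the same way with the last group, which now starts at the identity. ∎

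### Proof of Lemma 10

Choose origins at $p$ and at its successive images. The partial products are then linear maps $L_i$ on a ball of radius $r$ inside $U$. By Lemma 9 there is a smooth path of loose tuples, with partial products $L_i(s)$, such that
$$L_i(0)=L_i,\qquad L_k(s)=L_k,\qquad L_1(1)=\dots=L_{N+q}(1)=I.$$

For any $\varepsilon>0$ there is a smooth function $\sigma:[0,r]\to[0,1]$ that equals $1$ near $0$, equals $0$ near $r$, and satisfies $|t\sigma'(t)|\le\varepsilon$. This is because $\int_0^r dt/t$ diverges. On the ball, and periodically on its translates, replace the $i$-th partial product by
$$G_i(x)=L_i(\sigma(|x|))\,x.$$
Then $DG_i(x)=L_i(\sigma(|x|))+O(\varepsilon)$, with a constant that depends only on the path. For small $\varepsilon$ each $G_i$ is a periodic local diffeomorphism, and hence a diffeomorphism. With $G_0=\mathrm{id}$, the derivative tuples of the sequence $(G_iG_{i-1}^{-1})$ are either unchanged or close to the compact path. By Lemma 9 this is a loose sequence of sweeps. Its product is still $W$.

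There is a box $B\ni p$ on which $G_1,\dots,G_{N+q}$ are the identity in our coordinates. Given $b\in\mathcal D(B)$, Theorem 2 gives $b=b_N\cdots b_1$ with moves $b_i$ supported in $B$. Extend these periodically, and replace $G_i$ by $G_i\,b_{\min(i,N)}\cdots b_1$. The product becomes $Wb$. For a starting point in $B$, the first $N$ derivatives are those of the $b_i$, the next $q$ are $I$, and the last $q$ are unchanged. Such a tuple is loose by definition. For starting points outside $B+\mathbb Z^d$ nothing changes. ∎

### Proof of Lemma 11

Factor $C=a_d\cdots a_1$ and $C_l=a_{l,d}\cdots a_{l,1}$ as in Lemma 2, and put $F_i=a_i\cdots a_1$. The formula for the factors gives $\sup|a_{l,i}-a_i|\le(1+\operatorname{Lip}a_i)\,\delta$. Let $\alpha_i$ and $\alpha_{l,i}$ be the $i$-th components of $a_i$ and $a_{l,i}$.

Independently of $\delta$, fix a smooth function $\psi_{l,i}\ge0$ that is compactly supported in $F_{i-1}(O_l)$ and positive on $F_{i-1}(K_l)$. Take it so small that both functions $\alpha_i\pm\psi_{l,i}$ are strictly increasing in $x_i$. On $F_{i-1}(O_l)$, and periodically on its translates, replace $\alpha_i$ by
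$$\operatorname{median}(\alpha_i-\psi_{l,i},\ \alpha_{l,i},\ \alpha_i+\psi_{l,i}).$$
A median of continuous, strictly increasing functions is continuous and strictly increasing. We thus obtain maps $\tilde a_i\in A_i$, and they converge uniformly to $a_i$ as $\delta\to0$.

For small $\delta$ we have $\tilde a_i=a_{l,i}$ on a fixed neighborhood of $F_{i-1}(K_l)$, and this neighborhood contains $a_{l,i-1}\cdots a_{l,1}(K_l)$. So $\tilde C=\tilde a_d\cdots\tilde a_1$ has the required properties. ∎

### Proof of Lemma 13

All constructions are periodic, and "finite" and "compact" are meant modulo $\mathbb Z^d$. Choose $w\in X_0\cap\mathcal U$, with blocks $(C_m,S_{m,1},\dots,S_{m,k},C_m')$. Let $T_m$ be the composition of the first $m-1$ blocks, and put
$$H_{m,i}=S_{m,i}\cdots S_{m,1}C_mT_m\qquad(0\le i\le k).$$
These partial products determine the word.

*Step 1: linearizing.* Take $M$ grids of mesh $\rho=1/n$. On each patch of grid $m$, replace each $H_{m,i}$ by its first-order Taylor polynomial at the center. Interpolate in the margin with a rescaled copy of a fixed cutoff function, and keep all $T_m$. The change is $O(\rho^2)$ in the uniform norm and $O(\rho)$ in the $C^1$ norm. By Lemma 9, for small $\rho$ the new word still lies in $X_0\cap\mathcal U$.

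We may thus assume that $H_{m,i}$ is affine on each patch of grid $m$. Fix $\varepsilon>0$ such that $\mathcal U$ contains all words of $X$ within entrywise uniform distance $\varepsilon$ of $w$.

*Step 2: squeezing.* Choose compact sets $K_m\subset\operatorname{int}K_m^+$ inside the union of the patches of grid $m$, such that the cores of this grid lie in $\operatorname{int}K_m$.

Let $P$ be a patch of grid $m$. Let $H_0^P$ and $H_k^P$ be the affine maps that extend $H_{m,0}|_P$ and $H_{m,k}|_P$, with linear parts $L_0$ and $L_k$. The Bruhat decomposition gives
$$L_kL_0^{-1}=\Upsilon\,\Pi\,\Lambda,$$
where $\Upsilon$ is upper triangular, $\Pi$ is a permutation matrix, and $\Lambda$ is lower triangular. Use the coordinates $y=\Lambda L_0x$ for $P$. A *squeeze* for $P$ is a diffeomorphism $c_P$ of $\mathbb R^d$ that acts on each coordinate $y_i$ separately, by an increasing function, and moves points by less than $\delta$. We fix $\delta$ below.

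The derivative of $H_0^Pc_P(H_0^P)^{-1}$ has the form $\Lambda^{-1}D\Lambda$ with $D$ positive diagonal. It is therefore lower triangular with positive diagonal. The derivative of $H_k^Pc_P^{-1}(H_k^P)^{-1}$ has the form $\Upsilon\Pi D^{-1}\Pi^{-1}\Upsilon^{-1}$, which is upper triangular with positive diagonal. Hence
$$H_0^Pc_P(H_0^P)^{-1}C_m\qquad\text{and}\qquad C_m'H_k^Pc_P^{-1}(H_k^P)^{-1}$$
are sweeps. They converge uniformly to $C_m$ and $C_m'$ as $\delta\to0$, whichever squeezes we choose.

Apply Lemma 11 to $C_m$ with the sets $T_m(P)$, and to $C_m'$ with the sets $H_{m,k}(P)$. For small $\delta$ and any choice of squeezes, we obtain $\tilde C_m,\tilde C_m'\in\Sigma$ with
$$\tilde C_mT_m=H_{m,0}\,c_P,\qquad \tilde C_m'H_{m,k}=T_{m+1}\,c_P^{-1}\qquad\text{on }K_m^+\cap P.\tag{1}$$
Let $\tilde w\in X$ be the word with these outer entries and the old middle entries. Let $\tilde T_m$ be the composition of its first $m-1$ blocks, and put $e_m=T_m^{-1}\tilde T_m$.

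We fix $\delta$ so small that the following hold for every choice of squeezes.

- The word $\tilde w$ is within $\varepsilon/2$ of $w$.
- The $\delta$-neighborhood of $K_m$ lies in $K_m^+$.
- The map $e_m$ takes the cores of grid $m$ into $K_m$.
- The map $e_m^{-1}$ takes sets of diameter less than $\delta$ to sets of diameter less than $1/(2M)$.

By (1), the $m$-th blocks of $w$ and $\tilde w$ have the same composition on $T_m(K_m)$. Therefore
$$e_{m+1}(x)=e_m(x)\in K_m\qquad\text{whenever $x$ lies in a core of grid }m.\tag{2}$$

*Step 3: cells.* For each patch $P$ of grid $m$, choose finitely many hyperplanes $y_i=\text{const}$. We require that the closed bounded parallelepipeds they cut out cover $K_m\cap P$ and have diameter less than $\delta$. The interiors of those that meet $K_m\cap P$ are the *cells* of grid $m$. They are disjoint and lie in $K_m^+$.

Choose the constants generically, so that no $d+1$ hyperplanes from distinct grids, or integer translates of them, have a common point. This excludes only countably many proper affine subspaces of choices. Then, for any $d+1$ indices $m$, the cells of these grids cover the intersection of the corresponding sets $K_m$. By compactness, we can shrink every cell $R$ to a smaller concentric open cell $R^-$ so that this remains true.

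*Step 4: performing a diffeomorphism in each cell.* For each cell $R$ of grid $m$, apply Lemma 10 to the middle part of block $m$, at the image under $H_{m,0}$ of the center of $R$. Use disjoint neighborhoods that are so small that all resulting changes of entries are less than $\varepsilon/2$. We obtain boxes $B_R$.

Now choose the squeezes. In each coordinate $y_i$, let $c_P$ preserve every interval between consecutive hyperplanes, contract most of that interval toward its midpoint, and be the identity outside these intervals. We can arrange that $H_{m,0}c_P(R^-)\subset B_R$ for all cells $R\subset P$. This fixes $\tilde w$ and the maps $e_m$.

Let $\beta_m$ be any periodic diffeomorphism that is a product of elements of $\mathcal D(R^-)$, one for each cell $R$ of grid $m$. Conjugating the piece in $R^-\subset P$ by $H_{m,0}c_P$ gives an element of $\mathcal D(B_R)$. Insert all these elements using Lemma 10. The resulting word has loose middle parts and lies in $\mathcal U$.

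By (1), the composition of its $m$-th block is that of the $m$-th block of $\tilde w$, preceded by $T_m\beta_mT_m^{-1}$. This equals $\tilde T_{m+1}(e_m^{-1}\beta_me_m)\tilde T_m^{-1}$. Multiplying over all blocks gives
$$\mu(\tilde w)\,(e_M^{-1}\beta_Me_M)\cdots(e_1^{-1}\beta_1e_1)\in\mu(\mathcal U).\tag{3}$$

*Step 5: covering the torus.* Let $O_m$ be the union of the sets $e_m^{-1}(R^-)$ over the cells of grid $m$. We claim that $O_1,\dots,O_M$ cover the torus.

A point $x$ lies in a core of all but at most $d$ grids. Since $M=(d+1)^2$, it lies in cores of $d+1$ consecutive grids. By (2), the point $e_m(x)$ is the same for these $d+1$ indices, and it lies in all the corresponding sets $K_m$. By Step 3 it lies in a shrunken cell of one of these grids. So $x\in O_m$ for that index.

By (C), every $\varphi\in G$ near the identity is a product $\varphi_M\cdots\varphi_1$ with $\varphi_m$ supported in $O_m$. Here we lift each factor from the torus so that it preserves the components of $O_m$. These have diameter less than $1/(2M)$, so the product of the lifts is $\varphi$ itself.

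The map $e_m\varphi_me_m^{-1}$ is compactly supported in the shrunken cells of grid $m$, each of which is diffeomorphic to $\mathbb R^d$. By Lemma 12 it is a uniform limit of maps $\beta_m$ as in Step 4. By (3), $\mu(\tilde w)\varphi$ lies in the closure of $\mu(\mathcal U)$. This closure therefore contains a neighborhood of $\mu(\tilde w)$. ∎
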